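\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\pol}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\irr}{\mathrm{Irr}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}

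\title{Quantum rigidity of ergodic actions and of topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact quantum group acting faithfully and ergodically on a connected compact space is a classical group. This answers in full a question of D. Goswami and H. Huang, which A. Freslon, F. Taipe and S. Wang had settled for free easy quantum groups. We deduce Huang's conjecture that a compact space with an ergodic action of a compact quantum group is a homogeneous space of a compact group. We then drop ergodicity and show that a compact quantum group acting faithfully on a connected topological manifold is a compact Lie group, with no regularity assumption on the action.
\end{abstract}

\maketitle

\section{Introduction}

The quantum permutation group $S_N^+$ of S. Z. Wang \cite{Wan} shows that a classical space can have genuinely quantum symmetries, as soon as it consists of $N\geqslant 4$ points. D. Goswami conjectured that nothing of the kind happens for connected spaces. In this generality the conjecture is false, since H. Huang \cite{Hua1} found a faithful action of $S_N^+$ on a star made of $N$ intervals. That action is not ergodic and the star is not a manifold, so that two versions of the problem survived.

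The first one, asked in \cite{Hua1}, is whether a genuine compact quantum group can act faithfully and \emph{ergodically} on a connected compact space. A. Freslon, F. Taipe and S. Wang \cite{FTW1} used their Tannaka-Krein reconstruction theorem to show that $S_N^+$ and the other free orthogonal easy quantum groups cannot, and they later classified the classical actions of these quantum groups \cite{FTW2}. Their arguments rest on explicit knowledge of the representation category. Huang also conjectured in \cite{Hua2} that any compact Hausdorff space with an ergodic action of a compact quantum group is a homogeneous space of a compact group, and he proved this for countable spaces.

The second version concerns manifolds. D. Goswami and S. Joardar \cite{GJ} ruled out genuine isometric actions on compact connected Riemannian manifolds. Goswami \cite{Gos} extended this to smooth actions, and A. Chirvasitu and D. Goswami \cite{CG} treated actions preserving a geodesic distance. All these results assume some regularity of the action. To our knowledge, both versions of the problem, as well as Huang's conjecture, have remained open in general.

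We settle all three here. First, \emph{a compact quantum group acting faithfully and ergodically on a connected compact Hausdorff space is classical} (Theorem \ref{thm:ergodic}). Second, \emph{a compact Hausdorff space with an ergodic action is homeomorphic to $D\times K/L$, where $D$ is a product of finite sets and $K$ is a compact connected group} (Theorem \ref{thm:homogeneous}). Third, \emph{a compact quantum group acting faithfully on a compact Hausdorff space which contains a dense connected open topological manifold is a compact Lie group} (Theorem \ref{thm:manifold}).

The ergodic results come from the observation that smoothness is automatic. A finite-dimensional subrepresentation maps the space onto a subset of Euclidean space in which balls of equal radius have equal measure. Averaging over small balls shows that this subset is an analytic manifold on which the action is isometric.

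The non-ergodic case is harder, because orbits could a priori be Cantor sets or solenoids. For classical groups, excluding this is the Hilbert-Smith conjecture, proved by J. Pardon in dimension three \cite{Par} and in all dimensions in a recent preprint of OpenAI \cite{OAI}. We cannot simply apply that result, since no classical group is known to act on an open set at this stage. We prove instead a finiteness theorem for maps with totally disconnected fibres, which involves no group. Its strategy appears in \cite{OAI} for actions of the $p$-adic integers: one attaches signatures to the summands of a direct image sheaf, and compares them using Serre's theorem on odd spheres. In place of the Witt groups of \cite{OAI}, we use S. P. Novikov's signature of an open manifold \cite{Nov} with flat coefficients, as in M. Gromov's proof of the topological invariance of rational Pontryagin classes \cite{Gro}. No result of \cite{OAI} is assumed.

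The paper is arranged as follows. Section \ref{sec:prelim} introduces orbits and invariant kernels, and Section \ref{sec:ergodic} treats ergodic actions. In Section \ref{sec:local} we describe an arbitrary action near an orbit and state the finiteness theorem, which is applied to manifolds in Section \ref{sec:manifold}. Its proof is purely topological and is given in Appendix \ref{app}.

\subsection*{Conventions} All spaces are Hausdorff and manifolds have no boundary unless otherwise stated. Cohomology is sheaf cohomology, for which we refer to \cite{Bre2}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Actions on classical spaces}

We refer to \cite{DC} for the general theory. Let $\G$ be a compact quantum group, with Hopf $*$-algebra $\pol(\G)$, counit $\varepsilon$ and Haar state $h$. An action of $\G$ on a compact space $X$ is a coassociative unital $*$-homomorphism $\alpha:C(X)\to C(X)\otimes C(\G)$ such that $\alpha(C(X))(1\otimes C(\G))$ spans a dense subspace. The sum $\BB(X)$ of the spectral subspaces $\BB_\pi(X)$, $\pi\in\irr(\G)$, is a dense $*$-subalgebra on which $\pol(\G)$ coacts. For $x\in X$ we set
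\[
\rho_x(f)=\alpha(f)(x),\qquad \A_x=\rho_x(\BB(X)),\qquad \mu_x=h\circ\rho_x .
\]
On $\BB(X)$ we have $\Delta\rho_x=(\rho_x\otimes\id)\alpha$ and $\varepsilon\rho_x(f)=f(x)$. Each $\mu_x$ is an invariant probability measure, and $f\mapsto(x\mapsto\mu_x(f))$ is the conditional expectation onto the invariant functions. The action is \emph{ergodic} if these are constant. It is \emph{faithful} if the commutative algebras $\A_x$ together generate $\pol(\G)$; see \cite[Sec 3.1]{Hua2} for the equivalence with the other usual definitions. None of this changes if $C(\G)$ is replaced by its reduced version, so \emph{we assume that $h$ is faithful}.

A \emph{frame} is a continuous map $F=(f_1,\dots,f_l):X\to\R^l$ such that $\alpha(f_j)=\sum_if_i\otimes u_{ij}$ for a unitary representation $u$ with self-adjoint entries. The function $|F|^2$ is then invariant. Frames can be concatenated.

\begin{lem}\label{lem:frames}
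Any finite subset of $\BB(X)$ lies in the span of the entries of a frame.
\end{lem}

\begin{proof}
The subset lies in a finite-dimensional self-adjoint subcomodule $V$. If $f\in V$ and $\mu_x(|f|^2)=0$, then $\rho_x(f)=0$ and thus $f(x)=0$. Hence a finite convex combination of the measures $\mu_x$ defines an inner product on $V$. In an orthonormal basis of real functions, the matrix $u$ of the coaction has self-adjoint entries, and invariance of the measure reads $u^*u=1$. Since $u$ is invertible, it is unitary.
\end{proof}

\subsection{Orbits and invariant kernels}

Let $p:X\to X/\G$ be the map dual to the inclusion of the invariant functions. As in \cite{Hua2}, its fibres are called \emph{orbits}. We write $O_x$ for the orbit of $x$, and call a union of orbits \emph{saturated}.

Suppose that $\G$ acts on $X$ and $X'$. An \emph{invariant kernel} on $X\times X'$ is a uniform limit of real-valued functions $\sum_if_i(x)\overline{f_i'(y)}$, where $\alpha(f_j)=\sum_if_i\otimes u_{ij}$ and $\alpha(f'_j)=\sum_if'_i\otimes u_{ij}$ for one unitary representation $u$. Direct sums and tensor products show that invariant kernels form a closed real algebra, hence are stable under continuous functional calculus. If $F$ and $F'$ are frames for the same representation, then $|F(x)-F'(y)|^2$ is an invariant kernel.

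\begin{lem}\label{lem:kernel}
Let $\mu'$ be an invariant probability measure on $X'$. For an invariant kernel $k$, the operator $T_kg(x)=\int k(x,y)g(y)\,d\mu'(y)$ satisfies $\alpha T_k=(T_k\otimes\id)\alpha$ on $\BB(X')$. Moreover, for invariant kernels $k_1,\dots,k_j$, the joint law of the functions $k_i(x,\cdot)$ under $\mu'$ only depends on the orbit of $x$.
\end{lem}

\begin{proof}
We may assume $k=\sum_i f_i\otimes\overline{f'_i}$. In Sweedler's notation, invariance of $\mu'$ gives
\[
\sum_i\mu'(\overline{f'_i}g_{(0)})\,u_{ij}^*g_{(1)}=\mu'(\overline{f'_j}g)1,
\quad\text{hence}\quad
\mu'(\overline{f'_i}g_{(0)})\,g_{(1)}=\sum_ju_{ij}\,\mu'(\overline{f'_j}g).
\]
Tensoring with $f_i$ and summing yields the first claim. In particular $T_k1$ is invariant. Taking for $k$ a continuous function of $k_1,\dots,k_j$ yields the second claim.
\end{proof}

\begin{lem}\label{lem:support}
The support of $\mu_x$ is $O_x$, and the map $p$ is open.
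\end{lem}

\begin{proof}
We have $\mu_x(|f-f(x)|^2)=0$ for invariant $f$, so $\supp\mu_x\subset O_x$. For a frame $F$, the law of $|F(z)-F(\cdot)|^2$ under $\mu_x$ is the same for all $z\in O_x$, and its support contains $0$ when $z\in\supp\mu_x$. Thus $F(O_x)=F(\supp\mu_x)$ for all $F$, and $O_x=\supp\mu_x$ by compactness. Finally, if $U$ is open then so is $p^{-1}p(U)=\{x\mid\mu_x(U)>0\}$.
\end{proof}

It follows that $\ker\rho_x$ consists of the functions vanishing on $O_x$. The action therefore restricts to an ergodic action on $O_x$, and $\rho_x$ identifies $\BB(O_x)$ with $\A_x$. In particular $\dim\BB_\pi(O_x)\leqslant(\dim\pi)^2$, and distinct spectral subspaces are orthogonal in $L^2(\mu_x)$.

From now on, any compact space $O$ with an ergodic action is also called an orbit. It is \emph{of finite type} if it has an injective frame. We then view it inside $\R^l$, and $\BB(O)$ is the algebra of polynomial functions, since these form a dense subcomodule. Any orbit $O$ is the inverse limit of the finite type orbits $F(O)$, where $F$ runs over its frames. A continuous map $\phi$ between orbits is \emph{equivariant} if $\rho_x(g\circ\phi)=\rho_{\phi(x)}(g)$ for all $x$ and $g$. Such a map preserves the invariant measures, hence is onto.

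\begin{lem}\label{lem:maps}
Let $O$ and $O'$ be orbits.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For invariant kernels $k,k'$ on $O\times O'$, the set $\{(k(x,y),k'(x,y))\mid y\in O'\}$ does not depend on $x$.
\item Let $(F_j)_{j\geqslant1}$ be frames on $O$. If one fibre of the map $(F_j)_j$ is a singleton, then this map is injective.
\item Let $k\geqslant0$ be an invariant kernel on $O\times O'$. If $x'$ is the only zero of $k(x,\cdot)$, then $\A_{x'}\subset\A_x$. If the zero set of $k$ is the graph of a map $O\to O'$, then this map is equivariant.
\end{enumerate}
\end{lem}

\begin{proof}
The set in (1) is the support of the joint law. For (2), apply (1) to
\[
k(x,y)=\sum_j2^{-j}\min(1,|F_j(x)-F_j(y)|^2)\quad\text{and}\quad k'(x,y)=|F(x)-F(y)|^2,
\]
where $F$ is any frame. The implication $k(x,y)=0\Rightarrow k'(x,y)=0$ holds for one $x$, hence for all.

For (3), set $k_t=\max(0,t-k)$, so that $T_{k_t}1$ is a positive constant for $t>0$. The equivariant contractions $T_{k_t}/T_{k_t}1$ have a cluster point $L:\BB(O')\to\BB(O)$ as $t\to0$, because spectral subspaces are finite-dimensional. Whenever $x'$ is the only zero of $k(x,\cdot)$, we have $Lg(x)=g(x')$ for all $g$, hence $\rho_xL=\rho_{x'}$. Both claims follow.
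\end{proof}

\section{Ergodic actions}\label{sec:ergodic}

\subsection{Automatic smoothness}

We start with the geometry of finite type orbits. The first two paragraphs of the proof are known arguments on uniformly distributed measures, see \cite{KP} and \cite{Chr}. The action is then used to exclude singular points.

\begin{propo}\label{prop:smooth}
A finite type orbit $O\subset\R^l$ is a real algebraic set and an analytic submanifold of pure dimension, and its invariant measure $\mu$ is the normalized Riemannian volume. For real polynomials $f,g$, the function $\Gamma(f,g)=\langle\nabla f,\nabla g\rangle$, with gradients taken along $O$, is polynomial and
\begin{equation}\label{eq:gamma}
\alpha(\Gamma(f,g))(x)=\sum_a\partial_a\alpha(f)\,\partial_a\alpha(g),
\end{equation}
where $(\partial_a)$ is an orthonormal basis of $T_xO$.
\end{propo}

\begin{proof}
By Lemma \ref{lem:kernel}, the moments of $|z-\cdot|^2$ under $\mu$ are constant for $z\in O$. They are polynomials in $z$, so they keep the same values on the real Zariski closure of $O$. For $z$ in that closure, the law of $|z-\cdot|^2$ thus has $0$ in its support, which means that $z\in O$. Hence $O$ is algebraic. By stratification \cite{BCR}, the open set $O^\circ$ of points near which $O$ is an analytic submanifold is dense in $O$.

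The number $m(t)=\mu\{y\mid |x-y|<t\}$ does not depend on $x\in O$. Let $U\subset O^\circ$ be an open piece of dimension $d$ and let $\psi\geqslant 0$ be a nonzero element of $C_c(U)$. As $t\to0$,
\[
\iint_{|x-y|<t}\psi(x)\,d\mu(x)\,d\vol(y)\sim v_dt^d\mu(\psi),
\]
where $v_d$ is the volume of the unit ball of $\R^d$. Replacing $\psi(x)$ by $\psi(y)$ changes the integral by $o(m(t))$ and turns it into $m(t)\vol(\psi)$. Thus $m(t)/(v_dt^d)\to\mu(\psi)/\vol(\psi)>0$. It follows that $d$ does not depend on $U$ and that $\mu$ is a constant multiple of $\vol$ on $O^\circ$.

Let $L_tf(x)$ be the $\mu$-average of $f$ over the open ball of radius $t$ around $x$. This is a pointwise limit of operators $T_k$. Since spectral subspaces are finite-dimensional, $L_t$ is an equivariant endomorphism of $\BB(O)$. Therefore
\[
\Gamma_t(f,g)=\frac{d+2}{t^2}\big(L_t(fg)-fL_t(g)-L_t(f)g+fg\big)
\]
satisfies $\alpha(\Gamma_t(f,g))=\Gamma_t(f_{(0)},g_{(0)})\otimes f_{(1)}g_{(1)}$. In particular it stays in a finite-dimensional space as $t$ varies. The bracket, evaluated at $x$, is the average of $(f-f(x))(g-g(x))$. By Taylor's formula, $\Gamma_t(f,g)\to\langle\nabla f,\nabla g\rangle$ on the dense set $O^\circ$. Hence $\Gamma_t(f,g)$ converges to a polynomial $\Gamma(f,g)$, and \eqref{eq:gamma} holds on $O^\circ$.

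It remains to prove that $O^\circ=O$. Choose polynomials $P_{ij}$ representing $\Gamma(x_i,x_j)$. On $O^\circ$, the matrix $P$ is the orthogonal projection onto the tangent space, so it is a projection of rank $d$ on all of $O$. The vector fields $\xi_i=\sum_jP_{ij}\partial/\partial x_j$ are tangent to $O^\circ$, hence preserve the ideal of $O$. Along an integral curve, generators of this ideal satisfy a homogeneous linear differential system, so the local flows of the $\xi_i$ preserve $O$.

Given $x\in O$, choose $d$ of these fields which are independent at $x$, and a small affine ball $J$ through $x$ complementary to them. Composing the $d$ flows gives an analytic chart of $\R^l$ in which $O$ becomes $(-\delta,\delta)^d\times(O\cap J)$. Since $O^\circ$ is dense and $d$-dimensional, the isolated points of $O\cap J$ are dense in it. But a semialgebraic set has finitely many isolated points. Thus $O\cap J$ is finite and $x\in O^\circ$.
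\end{proof}

\subsection{Connected spaces}

We can now answer the question of Goswami and Huang. For later use we need a statement which allows disconnected orbits, so we give a direct argument. Its first step goes back to \cite{GJ}, and the second is a variant of a theorem of S. Goff on Hermitian matrix functions \cite{Gof}. We denote by $C_x$ the connected component of $x$ in $O_x$.

\begin{theo}\label{thm:ergodic}
Let a compact quantum group $\G$ act on a compact space $X$. For each $x\in X$, the algebra $\CC_x$ generated by the $\A_y$, $y\in C_x$, is commutative. In particular, if the action is faithful and ergodic and $X$ is connected, then $\G$ is a classical compact group.
\end{theo}

\begin{proof}
By Lemma \ref{lem:frames}, we may assume that $X$ is a finite type orbit. For a real polynomial $f$, write $\hat f=\alpha(f)$. This is an analytic map from $X$ to a finite-dimensional space of self-adjoint elements of $C(\G)$. Applying $\alpha$ to $\Gamma(fg,w)=f\Gamma(g,w)+g\Gamma(f,w)$ and using \eqref{eq:gamma}, we get
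\[
\sum_ac_a\,\partial_a\hat w=0\ \text{ for all }w,\qquad\text{where } c_a=[\partial_a\hat f,\hat g].
\]
Since $c_a^*=\partial_a(\widehat{gf})-(\partial_a\hat g)\hat f-(\partial_a\hat f)\hat g$, it follows that $\sum_ac_ac_a^*=0$. Thus $c_a=0$.

Let us restrict all functions to a geodesic $\gamma:\R\to X$, which is analytic. We claim that $[\hat f^{(j)},\hat g]=0$ for all $f,g$ and $j$. We know this for $j\leqslant1$. If it holds for $j$, differentiating gives
\[
[\hat f^{(j+1)},\hat g]=-[\hat f^{(j)},\hat g'],
\]
and the right-hand side commutes with $\hat g$. Now if $b$ is self-adjoint and commutes with $[a,b]$, then $e^{-itb}ae^{itb}=a+it[a,b]$ is bounded in $t$, so that $[a,b]=0$. This proves the claim. By analyticity, $\hat f(\gamma(t))$ commutes with $\hat g(\gamma(0))$ for all $t$. Any two points of a component are joined by a geodesic, hence $\CC_x$ is commutative. Under the last assumptions of the statement, $\CC_x=\pol(\G)$.
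\end{proof}

\begin{rem}
For $N\geqslant4$, the fusion rules show that any non-trivial action of $S_N^+$ is faithful. We thus recover \cite[Thm 6.5]{FTW1}.
\end{rem}

\subsection{Homogeneity}

Commutativity provides classical symmetries, though they are only partially defined. Let $\CC\subset\pol(\G)$ be a commutative unital $*$-subalgebra with $\Delta(\CC)\subset\CC\otimes\pol(\G)$, for instance $\CC_x$. Let $\Sigma(\CC)$ be the set of unital $*$-homomorphisms $\theta:\CC\to\pol(\G)$ with $\Delta\theta=(\theta\otimes\id)\Delta$. They preserve $h$ and the spectral subspaces. Hence they are injective, and $\Sigma(\CC)$ is compact for pointwise convergence. We set
\[
K(\CC)=\{\theta\in\Sigma(\CC)\mid\theta\CC=\CC\},\qquad X(\CC)=\{x\in X\mid\A_x\subset\CC\}.
\]
The set $X(\CC)$ is closed and $K(\CC)$ is a compact group. If $\CC$ is finitely generated, then $K(\CC)$ acts faithfully on a finite sum of spectral subspaces and is therefore a Lie group. This applies to $\CC_x$ when $O_x$ is of finite type.

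\begin{lem}\label{lem:theta}
Let $\theta\in\Sigma(\CC)$ and $x\in X(\CC)$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There is a unique point $\theta x$ with $\rho_{\theta x}=\theta\rho_x$. It depends continuously on $(\theta,x)$, and $\Sigma(\CC)x=O_x$. The resulting map $\theta:X(\CC)\to X(\theta\CC)$ is a homeomorphism which preserves invariant kernels and commutes with equivariant maps.
\item If $\CC_x\subset\CC$, then $\theta C_x=C_{\theta x}$ and $\theta\CC_x=\CC_{\theta x}$. The identity component $K(\CC_x)^0$ acts transitively on $C_x$.
\item An equivariant map between finite type orbits sends each component onto a component, by a map of the form $K/L'\to K/L$, where $K$ is a compact Lie group acting isometrically.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The sets $F(O_x)$ are real algebraic, so by compactness every $*$-character of $\BB(O_x)$ is the evaluation at a point of $O_x$. Let $\theta x$ be the point given by $\varepsilon\theta\rho_x$. Then $\rho_{\theta x}=(\varepsilon\theta\rho_x\otimes\id)\alpha=\theta\rho_x$. Continuity and compatibility with equivariant maps are clear from this, and the inverse is given by $\theta^{-1}\in\Sigma(\theta\CC)$. For $k=\sum_i f_i\otimes\overline{f_i'}$ we have $\sum_i\rho_x(f_i)\rho_y(f_i')^*=k(x,y)1$, so kernels are preserved. Finally, a point $y\in O_x$ defines a character of the closure of $\A_x$ in $C(\G)$. It extends to a character $\chi$ of the closure of $\CC$, and $\theta=(\chi\otimes\id)\Delta$ sends $x$ to $y$.

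(2) By continuity $\theta C_x\subset C_{\theta x}$, so $\theta\CC_x\subset\CC_{\theta x}$. By (1) there is likewise an equivariant injection $\CC_{\theta x}\to\CC_x$. Comparing dimensions of spectral subspaces gives $\theta\CC_x=\CC_{\theta x}$, and using $\theta^{-1}$ gives $\theta C_x=C_{\theta x}$. In particular, the stabilizer of $C_x$ in $K(\CC_x)$ is transitive on $C_x$. So is its identity component, because the quotient of $C_x$ by the latter is both connected and totally disconnected.

(3) Call the map $\phi$. The group $K(\CC_x)^0$ acts isometrically and transitively on $C_x$ and on $\phi(C_x)$, which is therefore a closed submanifold. The images $\phi(\theta C_x)=\theta\phi(C_x)$ of the components are mutually homeomorphic. They are finitely many and cover the target, so they have full dimension and are components.
\end{proof}

This is enough to prove Huang's conjecture.

\begin{theo}\label{thm:homogeneous}
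Let $X$ be a compact space with an ergodic action of a compact quantum group. Then $X$ is homeomorphic to $D\times K/L$, where $D$ is a product of finite sets and $L$ is a closed subgroup of a compact connected group $K$. In particular, a compact group acts transitively on $X$.
\end{theo}

\begin{proof}
Let $D$ be the space of components of $X$. Fix $x\in X$, let $\Sigma=\Sigma(\CC_x)$ and let $K'$ be the stabilizer of $C_x$ in $K(\CC_x)$. It acts freely on $\Sigma$ by composition, and $\theta\mapsto\theta C_x$ identifies $\Sigma/K'$ with $D$ by Lemma \ref{lem:theta}.

The map $\Sigma\to D$ has a continuous section, by the following standard argument. Zorn's lemma gives a pair $(J,s)$, maximal for lifting, where $J$ is a closed normal subgroup of $K'$ and $s$ is a continuous section of $\Sigma/J\to D$. If $J$ is non-trivial, there is a closed subgroup $J'\subsetneq J$, normal in $K'$, such that $J/J'$ is a Lie group. By Gleason's theorem \cite[II.5]{Bre1}, $\Sigma/J'\to\Sigma/J$ is locally trivial. As $D$ is compact and totally disconnected, $s$ lifts, a contradiction. Thus $J$ is trivial, and $(\delta,z)\mapsto s(\delta)z$ is a homeomorphism $D\times C_x\to X$. Moreover $C_x=K/L$ by Lemma \ref{lem:theta}.

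It remains to describe $D$. On a finite type orbit, let $g$ be the indicator function of a component. Along each component, the projections $\rho_y(g)$ commute and vary continuously, so they are constant. The finite-dimensional algebra of locally constant functions is thus invariant. Being stable under the spectral projections, it is a subcomodule of the algebra of polynomials. It follows that $D$ is an inverse limit of finite orbits $E_\beta$, which we index by ordinals.

Let $D_\beta$ be the image of $D$ in $\prod_{\gamma<\beta}E_\gamma$. The invariant measure of a finite orbit is uniform, so an equivariant map between finite orbits has fibres of constant size. Passing to the limit over finite sets of indices, the closed set $D_{\beta+1}\subset D_\beta\times E_\beta$ has fibres of constant size $n_\beta$ over $D_\beta$. These fibres are then locally constant subsets of $E_\beta$, so $D_{\beta+1}\cong D_\beta\times\{1,\dots,n_\beta\}$ over $D_\beta$. By transfinite induction, $D$ is homeomorphic to the compact group $\prod_\beta\mathbb{Z}/n_\beta\mathbb{Z}$.
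\end{proof}

\section{Local structure of actions}\label{sec:local}

\subsection{Tubes}

We return to an arbitrary action on $X$. A \emph{tube} over a finite type orbit $O$ is a saturated open set $T\subset X$ with a continuous map $r:T\to O$ which is equivariant on each orbit. It comes with the proper surjection
\[
q=(p,r):T\to p(T)\times O.
\]
We also define $\dim O_x$ as the supremum of the dimensions of the manifolds $F(O_x)$.

\begin{lem}\label{lem:tube}
Let $x\in X$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For any frame $F$, there is a tube $(T,r)$ over $F(O_x)$ with $x\in T$ and $r=F$ on $O_x$.
\item If $x$ has an open neighbourhood homeomorphic to $\R^n$, then $\dim O_x\leqslant n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $O=F(O_x)$. By Lemma \ref{lem:maps}, the distance $\delta(z)$ from $F(z)$ to $O$ is constant on orbits. Where it is small, $F(z)$ has a unique nearest point $r(z)$ in the compact submanifold $O$, and $r$ is continuous. On each orbit, the graph of $r$ is the zero set of $|F(z)-y|^2-\delta(z)^2$, so $r$ is equivariant.

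(2) Any frame $F_1$ starts an increasing sequence of frames $F_j$ whose fibres through $x$ intersect in $\{x\}$, since $x$ has a countable basis of neighbourhoods. By Lemma \ref{lem:maps}, $O_x=\varprojlim F_j(O_x)$. The connecting maps are fibre bundles by Lemma \ref{lem:theta}. A disc around $F_1(x)$ in $F_1(O_x)$ thus lifts to a disc through $x$ in $O_x$, and its dimension is at most $n$.
\end{proof}

\subsection{Admissible maps}

We now isolate the structure carried by $q$ near an orbit of maximal dimension. Let $q:N\to Y$ be a proper surjection of locally compact spaces with totally disconnected fibres, and let $\HH=q_*\C$ be the direct image of the constant sheaf. The stalk $\HH_y$ is the space of locally constant functions on $q^{-1}(y)$.

\begin{defi}
The map $q$ is \emph{admissible} if there are probability measures $\nu_y$ of full support on its fibres and a net $(e_\lambda)$ of endomorphisms of the sheaf $\HH$ such that:
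\begin{enumerate}
\item $y\mapsto\nu_y(g)$ is locally constant for each local section $g$ of $\HH$;
\item each $e_\lambda$ acts on the stalks $\HH_y\subset L^2(\nu_y)$ by orthogonal projections, whose ranks are finite and bounded in $y$;
\item in each stalk, the ranges of the $e_\lambda$ increase with $\lambda$ and their union is the whole stalk.
\end{enumerate}
\end{defi}

This property passes to restrictions over open subsets of $Y$.

Let $(T,r)$ be a tube over $O$ in which all orbits have dimension $\dim O$. By a \emph{cover} we mean an equivariant map $c:O'\to O$, where $O'$ is a finite type orbit of dimension $\dim O$. By Lemma \ref{lem:theta}, this is a finite covering with locally constant Jacobian. Every orbit $\omega\subset T$ is the inverse limit of the covers $(F,r)(\omega)$, where $F$ runs over the frames of $X$.

\begin{lem}\label{lem:extend}
Let $\omega\subset T$ be an orbit, $\Phi=(F,r)$ and $O'=\Phi(\omega)$. There is a tube $\phi:T'\to O'$ with $\omega\subset T'\subset T$, $c\circ\phi=r$ and $\phi=\Phi$ on $\omega$.
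\end{lem}

\begin{proof}
Choose $\delta>0$ such that distinct points of a fibre of $c$ are at distance more than $2\delta$. Since $c$ is open, for $x$ in a small saturated neighbourhood of $\omega$ there is a unique $\phi(x)\in c^{-1}(r(x))$ within distance $\delta$ of $\Phi(x)$. The graph of $\phi$ is the zero set of
\[
\max(0,|\Phi(x)-z|^2-\delta^2)+|r(x)-c(z)|^2 .
\]
Hence $\phi$ is continuous, and it is equivariant on each orbit by Lemma \ref{lem:maps}.
\end{proof}

\begin{propo}\label{prop:admissible}
If all orbits in a tube over $O$ have dimension $\dim O$, then $q=(p,r)$ is admissible.
\end{propo}

\begin{proof}
The invariant measure of a cover is its normalized volume. It therefore disintegrates over $O$ into probability measures on the fibres, with positive and locally constant weights. Passing to the limit, the fibres of $q$ are profinite and carry measures $\nu_{\omega,y}$ of full support. For a finite set $\Lambda\subset\irr(\G)$ stable under conjugation, put $\BB_\Lambda=\bigoplus_{\pi\in\Lambda}\BB_\pi$. On the stalk at $(\omega,y)$, let $e_\Lambda$ be the orthogonal projection onto the restrictions of the functions in $\BB_\Lambda(\omega)$. The ranks are bounded by $\sum_{\pi\in\Lambda}(\dim\pi)^2$ and the ranges exhaust the stalk. We define $e_\Lambda$ in the same way on the fibres of a cover $c:O'\to O$, and make two observations.

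First, \emph{on a cover, $e_\Lambda$ is locally constant}. Indeed, a real orthonormal basis $(f_i)$ of $\BB_\Lambda(O')$ is a frame, so $k(z,z')=\sum_if_i(z)f_i(z')$ is an invariant kernel. The range of $e_\Lambda$ over $y$ is that of the matrix $(k(z,z'))_{z,z'\in c^{-1}(y)}$. Lemma \ref{lem:maps}, applied to $k$ and $|c(z)-c(z')|^2$, shows that $k$ takes finitely many values on the set $\{c(z)=c(z')\}$. The matrix is thus locally constant in $y$.

Second, \emph{if $\phi:\omega'\to O'$ is equivariant and $c\circ\phi=r$, then on each fibre $\phi^*$ is isometric and commutes with $e_\Lambda$}. Indeed, $\phi$ factors through the large enough covers approximating $\omega'$. Since $\phi$ preserves the invariant measures, it preserves their continuous disintegrations, and the conditional expectation $\phi_*:L^2(\omega')\to L^2(O')$ induces on each fibre the adjoint of $\phi^*$. Now $\phi^*$ respects spectral subspaces, and so does $\phi_*$ because they are orthogonal. Thus both $\phi^*$ and its adjoint respect the ranges of $e_\Lambda$.

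By Lemma \ref{lem:extend}, any germ of $\HH$ at $(\omega,y)$ is represented by $g\circ\phi$, where $\phi:T'\to O'$ is a tube over a cover and $g$ is locally constant near $c^{-1}(y)$. By the two observations, $\nu(g\circ\phi)$ is locally constant and $e_\Lambda(g\circ\phi)=(e_\Lambda g)\circ\phi$ is a section of $\HH$.
\end{proof}

On a manifold, admissible maps are severely constrained. The following theorem is proved in Appendix \ref{app}. Its conclusion is reminiscent of A. V. \v{C}ernavski\u{\i}'s theorem \cite{Cer}, in which the fibres are assumed to be finite.

\begin{theo}\label{thm:finite}
Let $N$ be an open subset of $\R^n$ and let $q:N\to Y$ be admissible. Assume that $Y$ is connected and that $H^n_c(Y;\C)\neq0$. Then there is an integer $\kappa$ such that all fibres of $q$ have at most $\kappa$ points, with equality over a dense subset of $Y$.
\end{theo}

\section{Actions on topological manifolds}\label{sec:manifold}

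In this section $M$ is a non-empty connected open subset of $X$ which is a topological $n$-manifold. It is not assumed to be saturated. By Lemma \ref{lem:tube}, we can set $d=\max_{x\in M}\dim O_x$.

\subsection{Principal points}

A point of $X$ is \emph{principal} if it lies in a tube $(T,r)$ over a $d$-dimensional orbit such that $r$ is injective on every orbit of $T$. Principal points form a saturated open set. On this set, $\CC_x=\CC_{r(x)}$ is finitely generated and locally constant in $x$.

\begin{lem}\label{lem:principal}
The following hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There is a principal point in $M$.
\item Let $x_0\in M$ lie in a tube $(T,r)$ over a $d$-dimensional orbit $O$, and in the closure of an open set $G\subset T$. If $r$ is injective on $O_{x_0}$ and on all orbits meeting $G$, then $x_0$ is principal.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), choose $x_0\in M$ and a frame $F$ such that $O=F(O_{x_0})$ has dimension $d$. Enlarging $F$, we may assume that its fibre through $x_0$ lies in a chart of $M$. Let $(T,r)$ be the tube of Lemma \ref{lem:tube}. In both (1) and (2), we may shrink $T$ so that all its orbits meet $M$. Then $q$ is admissible. By properness, $q(x_0)$ has an open neighbourhood $W$ whose preimage lies in a chart. As a quotient of this preimage, $W$ is locally connected.

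(1) We claim that $H^n_c(Y;\C)\neq0$ for some open set $Y\subset W$. The measures $\nu$ make $\C$ a direct summand of $\HH$, so $H^{n+1}_c(Y;\C)\subset H^{n+1}_c(q^{-1}Y;\C)=0$ for all such $Y$. Any sheaf of vector spaces on $W$ is a directed union of finite iterated extensions of sheaves $\C_Y/\C_{Y'}$, with $Y'\subset Y$ open. If the claim failed, $H^n_c(W;\cdot)$ would thus vanish on all sheaves. But $H^n_c(W;\HH)=H^n_c(q^{-1}W;\C)\neq0$.

We may take $Y$ connected and apply Theorem \ref{thm:finite}. Let $(\omega,y)\in Y$ have a fibre of maximal size $\kappa$, choose a frame which is injective on this fibre, and let $\phi:T'\to O'$ be given by Lemma \ref{lem:extend}. For $\omega'$ close to $\omega$, the map $\phi$ sends $q^{-1}(\omega',y)$ onto $c^{-1}(y)$, which has $\kappa$ points. It therefore does so bijectively. By Lemma \ref{lem:maps}, $\phi$ is injective on $\omega'$. Hence the points of $\omega\cap M$ are principal.

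(2) Let $Y$ be the component of $q(x_0)$ in $W$. Over the non-empty open set $Y'=Y\cap(p(G)\times O)$, the map $q$ is a homeomorphism. The nonzero map $H^n_c(q^{-1}Y';\C)\to H^n_c(q^{-1}Y;\C)$ therefore factors through $H^n_c(Y;\C)$. Theorem \ref{thm:finite} applies, and its density statement forces $\kappa=1$. By Lemma \ref{lem:maps}, $r$ is injective on all orbits close to $O_{x_0}$.
\end{proof}

\subsection{The rigidity theorem}

Commutativity now holds on a non-empty open subset of $M$, and we have to propagate it. We will use Newman's theorem: a homeomorphism of finite order of a connected manifold which fixes a non-empty open set pointwise is the identity \cite[III.9]{Bre1}. The idea is that it leaves room for nothing but reflections along the boundary of our open set, and that two points have no quantum permutations.

\begin{theo}\label{thm:manifold}
Let a compact quantum group $\G$ act on a compact space $X$, and let $M\subset X$ be a connected open subset which is a topological manifold. Then the algebras $\A_x$, $x\in\overline{M}$, lie in one finitely generated commutative subalgebra of $\pol(\G)$. In particular, if $M$ is dense and the action is faithful, then $\G$ is a compact Lie group.
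\end{theo}

\begin{proof}
Let $\CC$ be the algebra $\CC_x$ of a principal point of $M$, and set $\Sigma=\Sigma(\CC)$ and $K=K(\CC)$. The set
\[
\Omega=\{x\in X\mid x\text{ is principal and }\CC_x=\CC\}
\]
is open and meets $M$, and $\overline\Omega\subset X(\CC)$. For $\theta\in\Sigma$, the set $\theta\Omega$ is the open set defined in the same way from $\theta\CC$. Thus the compact Lie group $K$ acts on $\overline\Omega$, and $\theta\Omega\cap\theta'\Omega=\emptyset$ unless $\theta\CC=\theta'\CC$. It suffices to prove that $M\subset\overline\Omega$. Assume the contrary. Since $M$ is connected, the boundary of $\overline\Omega$ then meets $M$ in a non-empty set $Z$.

\emph{Step 1: choice of a boundary point.} The algebra $\CC$ is finitely generated, so $\Sigma$ embeds in a finite-dimensional vector space, in such a way that each condition $\theta a=a$ with $a\in\CC$ is polynomial. The sets
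\[
\Sigma_z=\{\theta\in\Sigma\mid\theta z=z\}=\{\theta\in\Sigma\mid\theta=\id\text{ on }\A_z\}
\]
are therefore Zariski closed in $\Sigma$. By Hilbert's basis theorem, we can choose $x_0\in Z$ with $\Sigma_{x_0}$ minimal, and a frame $F=(f_i)$ such that the conditions $\theta\rho_{x_0}(f_i)=\rho_{x_0}(f_i)$ define $\Sigma_{x_0}$. Then $F(\theta x_0)=F(x_0)$ implies $\theta x_0=x_0$. By Lemmas \ref{lem:theta} and \ref{lem:maps}, $F$ is injective on $O=O_{x_0}$. We thus have a tube $r:T\to O$ which is the identity on $O$.

Let $S=r^{-1}(x_0)$. Since $r$ commutes with $\Sigma$, we have
\begin{equation}\label{eq:fibre}
O_z\cap S=\Sigma_{x_0}z\quad\text{and}\quad\Sigma_z\subset\Sigma_{x_0}\qquad\text{for }z\in\overline\Omega\cap S.
\end{equation}
If $z\in Z\cap S$, minimality gives $O_z\cap S=\{z\}$, so that $r$ is injective on $O_z$.

\emph{Step 2: a product neighbourhood.} Take $x\in\Omega\cap T$ with $r(x)\in C_{x_0}$. By Lemma \ref{lem:theta}, $K^0$ is transitive on $r(C_x)=C_{x_0}$. On a small open geodesic ball $D\subset O$ centred at $x_0$, there is thus a continuous map $s:D\to K$ with $s(y)x_0=y$ and $s(x_0)=1$. The fibre of the proper map $q$ through $x_0$ is a singleton. After shrinking $T$ and $D$, the open set $E=r^{-1}(D)$ therefore lies in a chart of $M$. Set $A=\overline\Omega\cap E$. Then
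\[
D\times(\overline\Omega\cap S)\to A,\qquad(y,z)\mapsto s(y)z
\]
is a homeomorphism. By invariance of domain, $s(y)z$ is interior to $\overline\Omega$ if and only if $z$ is. Hence $Z\cap E=s(D)(Z\cap S)$, and $r$ is injective on every orbit meeting $Z\cap E$. Let $N$ be the component of $x_0$ in $E$. The open sets $N\cap\Omega$ and $N\setminus A$ are non-empty.

\emph{Step 3: symmetries preserving $\Omega$.} The compact Lie group $H=K\cap\Sigma_{x_0}$ acts on $A$ by $\eta\cdot s(y)z=s(y)\eta z$, and this action is trivial on $Z\cap E$. It extends by the identity to a continuous action on $E$, which fixes $x_0$ and so preserves $N$. Elements of finite order are dense in $H$, and $N\setminus A$ is fixed. By Newman's theorem, $H$ acts trivially on $N$.

\emph{Step 4: the other symmetries.} Let $\theta\in\Sigma_{x_0}\setminus K$. It acts on $C_{x_0}$ as an isometry fixing $x_0$, hence preserves $D$. The formula
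\[
\widetilde\theta(s(y)z)=\theta\,s(\theta^{-1}y)z
\]
defines a homeomorphism from $A$ onto $\theta A=\overline{\theta\Omega}\cap E$. It preserves both $r$ and the orbits, so it is the identity on $Z\cap E$. The set $\widetilde\theta(A\setminus Z)$ is open by invariance of domain, and it misses $\Omega$. Hence it misses $A$, and $A\cap\theta A=Z\cap E$.

We can thus define a continuous involution of $E$ as $\widetilde\theta$ on $A$, its inverse on $\theta A$, and the identity elsewhere. It preserves $N$ and moves the points of $N\cap\Omega$. This and Newman's theorem yield
\begin{equation}\label{eq:twosides}
\theta(A\cap S\cap N)\subset N\subset A\cup\theta A .
\end{equation}

\emph{Step 5: conclusion.} Let $x\in\Omega\cap S\cap N$. We claim that $O_x\cap S=\{x\}$. By Step 3, $Hx=\{x\}$. Let $\theta,\theta'\in\Sigma_{x_0}\setminus K$. By \eqref{eq:twosides}, $\theta'x\in A\cup\theta A$. The open set $\theta'\Omega$ contains this point and misses $\Omega$, so it meets $\theta\Omega$. Hence $\theta'\CC=\theta\CC$, the map $\theta^{-1}\theta'$ belongs to $H$, and $\theta'x=\theta x$. By \eqref{eq:fibre}, if the claim fails then $O_x\cap S$ consists of two points $x$ and $x'=\theta x$, with $\theta\notin K$.

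In that case, let $F'$ be an injective frame on $O_x$ and consider the invariant kernel
\[
k(z,z')=|F(r(z))-F(r(z'))|^2+\big(|F'(z)-F'(z')|^2-|F'(x)-F'(x')|^2\big)^2 .
\]
The only zero of $k(x,\cdot)$ is $x'$, and conversely. By Lemma \ref{lem:maps}, $\A_x=\A_{x'}$. Now $\CC$ is generated by the algebras $\A_{\eta x}=\eta\A_x=\A_{\eta x'}$ for $\eta\in K^0$, and $\eta x'\in C_{x'}$. Thus $\CC\subset\CC_{x'}=\theta\CC$. Comparing dimensions of spectral subspaces gives $\theta\in K$, which is absurd. This proves the claim.

Any point of $\Omega\cap N$ is of the form $s(y)x$ with $x$ as above, because $D$ is connected. By Lemma \ref{lem:maps}, $r$ is therefore injective on all orbits meeting $\Omega\cap N$. In particular $\dim O=d$, and $x_0$ is principal by Lemma \ref{lem:principal}. Since $\CC_x$ is locally constant on principal points, $x_0$ lies in the open set $\Omega$. This contradicts $x_0\in Z$.

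Finally, if $M$ is dense and the action is faithful, then $\pol(\G)=\CC$ is commutative and finitely generated, so that $\G$ is a compact Lie group.
\end{proof}

\begin{rem}
The theorem covers compact connected topological manifolds, with or without boundary, and non-compact connected manifolds through their one-point compactification. It also covers singular spaces such as compact connected orbifolds and irreducible complex projective varieties. The connectedness of $M$ cannot be weakened to that of $X$, as Huang's star shows. When $\G$ is assumed to be classical and $X$ is a manifold, the statement is the compact case of the Hilbert-Smith conjecture, for which priority belongs to \cite{OAI}.
\end{rem}

\appendix

\section{A finiteness theorem for admissible maps}\label{app}

We prove here Theorem \ref{thm:finite} and keep its notations. Multiplying $N$ and $Y$ by a Euclidean space, we may assume that $n=2m+1\geqslant3$.

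\subsection{Signatures of bands}

Since $q$ is proper with totally disconnected fibres, its higher direct images vanish. For an open set $W\subset Y$ and a local system $\VV$ on $W$, we thus have
\[
H^*(q^{-1}W;q^*\VV)=H^*(W;\HH\otimes\VV),
\]
and similarly with compact supports, compatibly with cup products. We drop $q^*$ from the coefficients.

The measures give a sheaf morphism $\nu:\HH\to\C$. For each component $N_j$ of $N$, the weight $w_j=\nu_y(N_j)$ is locally constant in $y$, hence constant and positive. As fibres are compact, there are finitely many components. The composite of $q^*:H^n_c(Y;\C)\to H^n_c(N_j;\C)\cong\C$ with $\nu_*$ is multiplication by $w_j$. Hence $q^*$ is injective, and $H^n_c(Y;\Q)$ is one-dimensional. Fix an isomorphism $\tau:H^n_c(Y;\Q)\to\Q$, and orient $N_j$ so that $\int_{N_j}q^*=d_j\tau$ with $d_j>0$. Then
\begin{equation}\label{eq:integral}
\tau\circ\nu_*=\sum_j\frac{w_j}{d_j}\int_{N_j}\qquad\text{on }H^n_c(N;\C).
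\end{equation}
We simply write $\int$ for this weighted integral. Stokes' formula and Poincar\'e duality hold for it.

A \emph{band} is a triple $(W,\phi,\VV)$. Here $W\subset Y$ is open, $\phi:W\to[0,1]$ is continuous, the closure $\Xi$ of $\{0<\phi<1\}$ in $W$ is compact, and $\VV$ is a finite rank local system on $W$ with a non-degenerate, possibly indefinite, Hermitian form. The map $e^{2\pi i\phi}$ equals $1$ outside $\Xi$ and defines a class $\zeta\in H^1_c(W;\Q)$. This class does not change if $\phi$ is modified on a compact set. The inner product of $\HH$ and the form of $\VV$ give a Hermitian form
\[
b(a,a')=i^m\tau(\zeta\cup\langle a,a'\rangle)\qquad\text{on }H^m(W;\HH\otimes\VV).
\]
Let $U=q^{-1}W$, and let $\psi$ be a smooth real function on $U$ equal to $\phi\circ q$ outside a compact set. By \eqref{eq:integral}, in de Rham cohomology
\[
b(a,a')=i^m\int d\psi\wedge\langle a,a'\rangle .
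\]
This factors through restriction to a compact submanifold with boundary, so $b$ has finite rank.

By a \emph{projection} we mean one of the $e_\lambda$, the identity $1$ of $\HH$, or the projection $e_0$ onto the constants. A projection $e$ acts on all the cohomology groups above, compatibly with restrictions, and is self-adjoint for $b$. We denote by $\sigma_e(W,\phi,\VV)$ the signature of $b$ on the range of $e$. The next lemma adapts an argument of Novikov \cite{Nov}.

\begin{lem}\label{lem:shrink}
If $W'\subset W$ is an open set containing $\Xi$, then $\sigma_e(W',\phi,\VV)=\sigma_e(W,\phi,\VV)$.
\end{lem}

\begin{proof}
Comparing both sets with a smaller one, we may assume that $W'$ is relatively compact in $W$. Set
\[
U'=q^{-1}W',\qquad U_+=U'\cup\{\phi\circ q>1/2\},\qquad U_-=U'\cup\{\phi\circ q<1/2\},
\]
and choose $\psi$ equal to $\phi\circ q$ outside a compact subset of $U'$. Then $\supp\psi\subset U_+$ and $\supp(1-\psi)\subset U_-$.

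Let $E$ be the finite-dimensional quotient of $H^m(U';\VV)$ by the radical of $b$, and let $A\subset E$ be the image of $H^m(U;\VV)$. Let $I_\pm\subset E$ be the image of those classes in $H^m(U_\pm;\VV)$ which vanish on $U_\pm\setminus q^{-1}L$ for some compact $L\subset W$. These are the classes of closed forms on $U_\pm$ vanishing outside a compact subset of $U$. All three subspaces are stable under $e$. We claim that $I_+$ and $I_-$ are isotropic and that
\[
A^\perp=I_++I_- .
\]

Let $a,a'$ be closed forms on $U_+$, with $a$ vanishing outside a compact subset of $U$. Then $\psi\langle a,a'\rangle$ has compact support in $U_+$, so $b(a,a')=0$ by Stokes' formula. Thus $I_+$ is isotropic and orthogonal to $A$. The same holds for $I_-$, using $1-\psi$. Conversely, let $a$ be a closed form on $U'$ whose class is orthogonal to $A$. By Poincar\'e duality on $U$, we have $d\psi\wedge a=d\beta$ for a form $\beta$ with compact support in $U$. The forms $(1-\psi)a+\beta$ on $U_+$ and $\psi a-\beta$ on $U_-$ are well defined and closed, vanish outside a compact subset of $U$, and add up to $a$ on $U'$. This proves the claim.

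The orthogonal of $eA$ in the non-degenerate space $eE$ is therefore $eI_++eI_-$, and
\[
\sign(eE)=\sign(eA)+\sign(eI_++eI_-).
\]
The last term vanishes, because the form pulled back to $eI_+\oplus eI_-$ changes sign under $(a,a')\mapsto(a,-a')$. The other two terms are the signatures of the statement.
\end{proof}

\subsection{Maps to the sphere}

Let $S$ be a closed oriented hyperbolic surface. A lift of its holonomy to $SL_2(\R)\cong SU(1,1)$ defines a Hermitian local system, and the intersection form on the corresponding first cohomology group has nonzero signature. This is the twisted signature theorem of G. Lusztig and W. Meyer \cite{Lus,Mey}, which gives $\pm4(g-1)$ in genus $g$. The external tensor power is a Hermitian local system $\VV$ on the product $B$ of $m$ copies of $S$, and $\sign(B,\VV)\neq0$. Iterating an open embedding $S\times\R\subset\R^3$, we fix an oriented open embedding
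\[
B\times\R\subset\R^n\subset \mathbb{S}^n=\R^n\cup\{\infty\}.
\]
We also fix a continuous function $\phi_0:B\times\R\to[0,1]$ which equals $0$ on $B\times(-\infty,-1]$ and $1$ on $B\times[1,\infty)$.

Let $Y^+$ be the one-point compactification of $Y$. For a pointed map $f:Y^+\to \mathbb{S}^n$, we set
\[
\sigma_e(f)=\sigma_e\big(f^{-1}(B\times\R),\phi_0\circ f,f^*\VV\big),\qquad\deg f=\tau(f^*[\mathbb{S}^n])\in\Q,
\]
where $[\mathbb{S}^n]$ is the orientation class in cohomology.

\begin{lem}\label{lem:degree}
For each projection $e$, there is a number $c(e)$ such that $\sigma_e(f)=c(e)\deg f$ whenever $\deg f>0$. Moreover, for any non-empty open set $W\subset Y$, there is a map of positive degree equal to $\infty$ outside $W$.
\end{lem}

\begin{proof}
Let $f'$ be uniformly close to $f$. By Lemma \ref{lem:shrink}, both $\sigma_e(f)$ and $\sigma_e(f')$ can be computed on $f^{-1}(B\times(-3,3))$. There, the two maps to $B$ are homotopic, so the local systems are isometric. The functions $\phi_0\circ f$ and $\phi_0\circ f'$ agree outside the compact set $f^{-1}(B\times[-2,2])$. Hence $\sigma_e(f)=\sigma_e(f')$, and $\sigma_e$ is a homotopy invariant.

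For $k\geqslant1$, let $\pi_k:\mathbb{S}^n\to \mathbb{S}^n$ send each of $k$ disjoint balls of $\R^n$ onto $\R^n$ by an oriented homeomorphism, and the rest to $\infty$. The band of $\pi_kf$ is the disjoint union of the bands of $k$ maps homotopic to $f$. Thus $\sigma_e(\pi_kf)=k\sigma_e(f)$.

Since $n$ is odd, the homotopy groups of $\mathbb{S}^n$ above degree $n$ are finite \cite{Ser}. The mapping telescope of $\pi_2,\pi_3,\dots$ is therefore a $K(\Q,n)$, and it represents the rational cohomology of compact spaces. A map or a homotopy from a compact space lands in a finite part of the telescope. This has two consequences. If $\deg f=\deg f'$, then $\pi_kf$ and $\pi_kf'$ are homotopic for some $k$. And any class in $H^n_c(W;\Q)$ has a positive multiple which comes from a pointed map $W^+\to \mathbb{S}^n$.

If $f$ and $f'$ have positive degrees, choose $k,k'\geqslant1$ with $\deg\pi_kf=\deg\pi_{k'}f'$. The first consequence gives $k\sigma_e(f)=k'\sigma_e(f')$, which proves the existence of $c(e)$. The map $H^n_c(W;\Q)\to H^n_c(Y;\Q)$ is nonzero, as one sees by applying \eqref{eq:integral} to a bump form in $q^{-1}W$. The second consequence then gives the required map.
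\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Fix a map $f$ of positive degree and let $(W,\phi,\VV)$ be its band. We compute the constants $c(e)$ in three steps.

First, $c(1)\neq0$. Indeed, the previous constructions apply to the identity map of $N_j$, with $\tau=\int_{N_j}$. Testing on the collapse onto a ball, whose band is $B\times\R$, shows that the corresponding constant is $\sign(B,\VV)$. By \eqref{eq:integral}, the form of $f$ is an orthogonal sum of positive multiples of the forms of the maps $f\circ q|_{N_j}$. Hence $c(1)=\sign(B,\VV)\sum_jd_j\neq0$.

Second, $c(e_\lambda)=c(1)$ for large $\lambda$. Indeed, $\HH$ is the directed union of the sheaves $e_\lambda\HH$, and cohomology with compact supports commutes with directed unions. Given $a\in H^m(W;\HH\otimes\VV)$, the compactly supported class $\zeta\cup a$ is thus fixed by $e_\lambda$ for large $\lambda$. Then $a-e_\lambda a$ lies in the radical of $b$. As $b$ has finite rank, $e_\lambda$ is eventually the identity modulo the radical.

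Third, if $e_\lambda$ has constant rank $j$ on a non-empty open set, then $c(e_\lambda)=j\,c(e_0)$. Indeed, inner products of local sections are locally constant, so an orthonormal basis of $e_\lambda\HH_y$ extends to orthonormal sections near $y$. On a smaller open set $W'$, the sheaf $e_\lambda\HH$ is thus isometric to the sum of $j$ copies of $e_0\HH=\C$. It is enough to test on a map of positive degree equal to $\infty$ outside $W'$.

The extension of orthonormal bases also shows that the rank of $e_\lambda$ is lower semicontinuous. It is bounded, so its maximum over any non-empty open set is attained on an open subset. By the three steps, $c(e_0)\neq0$, and for large $\lambda$ each such maximum equals $\kappa=c(1)/c(e_0)$. Therefore $\dim\HH_y\leqslant\kappa$ for all $y$, with equality on a dense set. Since $q^{-1}(y)$ is compact and totally disconnected, it has exactly $\dim\HH_y$ points.
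\end{proof}

\end{document}
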